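\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Universality of the entire spectrum]{Universality of the Entire Spectrum and of Pair Statistics for Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
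\subjclass[2020]{Primary: 60B20, 60F05.}
\keywords{Random Matrices, Universality, Central Limit Theorem}

\begin{abstract}
We study statistics of a real symmetric Wigner matrix that involve all $N$ eigenvalues at the scale of their spacing. For arbitrary subgaussian entries, including random signs, we couple the matrix with a GOE matrix so that all $N$ eigenvalues agree to within $N^{-1-c}$ after an explicit cubic correction. We also prove that microscopic pair counting statistics have universal Gaussian fluctuations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $H$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent and centered. We call $H$ a Wigner matrix if the variables $\sqrt N H_{ab}$, $a<b$, have a common subgaussian law of variance one, and the variables $\sqrt N H_{aa}$ have a common subgaussian law of positive variance. The basic example has all entries equal to $\pm N^{-1/2}$. Gaussian laws of variances $1$ and $2$ give the Gaussian Orthogonal Ensemble (GOE), whose eigenvalue density is proportional to
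\[
\prod_{j<k}|\lambda_j-\lambda_k|\,\prod_j e^{-N\lambda_j^2/4}.
\]
Throughout, $G$ is a GOE matrix and eigenvalues are listed in increasing order. We write $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ and define $\gamma_j$ by $\int_{-2}^{\gamma_j}\rho=(j-\frac12)/N$.

The Wigner--Dyson--Mehta conjecture says that, at the scale of the spacing, the eigenvalues of $H$ behave like those of $G$. It has been proved for correlation functions and for finitely many gaps, see \cite{EPRSY}, \cite{TV}, \cite{ESY}, \cite{EY}, \cite{BEYY}. The four moment theorem of Tao and Vu \cite{TV} can follow $N^{c}$ eigenvalues for a small $c>0$.

Many statistics, however, involve the whole spectrum. The one that motivates this paper is the pair counting statistic
\begin{equation}\label{pairs}
S_N(H)=\sum_{i\ne j}\chi(\lambda_i)\,f\big(N\rho(\lambda_i)(\lambda_i-\lambda_j)\big),
\end{equation}
the analogue of the sums studied by Montgomery \cite{Mon} for the zeros of the zeta function. For the circular unitary ensemble, Aguirre, Soshnikov and Sumpter \cite{ASS} proved that such a sum has Gaussian fluctuations of order $\sqrt N$. We refer to \cite{AS} for mesoscopic scales and to \cite{Sos} for the earlier theorem on spacings. Whether limit theorems of this kind extend beyond the circular ensembles is discussed in \cite{KS}. Local universality determines only the leading term of $S_N(H)$, which is of order $N$.

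The closest results on the whole spectrum require regularity of the entries. If $H$ has a Gaussian component, the coupling of Dyson Brownian motions introduced in \cite{BEYY} matches all its gaps with GOE gaps. Optimal estimates are due to Bourgade \cite{Bou} in the bulk and to Landon and Xian \cite{LX} up to the edges. The reverse heat flow \cite{EPRSY} extends them to entries with a smooth density. For discrete entries, universality has been established one statistic at a time, for example for the largest gaps in \cite{LLM} and, with a rate, for a single gap in \cite{Zha}.

This paper removes the regularity assumption. We show that the entire spectrum of any Wigner matrix is a GOE spectrum, up to a cubic correction and an error much smaller than the spacing (Theorem \ref{main}). We also prove the central limit theorem for \eqref{pairs} (Theorem \ref{clt}).

The proof of Theorem \ref{main} starts from the observation that resampling the entries one at a time preserves the law of $H$, while the eigenvalues move with approximately the drift and covariance of Dyson Brownian motion. For sign matrices this idea is due to Joyner and Smilansky \cite{JS}. The obstacle is that about $N$ steps already move each eigenvalue by one spacing. For a given starting matrix, this is too few steps for a Gaussian approximation in dimension $N$. The steps, however, are determined by the eigenvectors, and we may average over these given the eigenvalues. The rounded eigenvalues carry about $N\log N$ bits. We show that even $N^{1.1}$ bits do not allow one to predict more than a small fraction of the possible steps. The unpredictable steps are then handled by a Hermite expansion, in the spirit of Bonis \cite{Bon}.

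Theorem \ref{clt} is proved by extrapolation in the size of the Gaussian component. This device is related to the reverse heat flow and to the polynomial method of \cite{CGTH}.

We state the results in Section 2. In Section 3 we reduce Theorem \ref{main} to three propositions. Section 4 contains the eigenvector estimates, and the propositions are proved in Sections 5--7. Theorem \ref{clt} is proved in Section 8. Perturbation theory and the GOE computation are deferred to Appendices 1 and 2.

An event holds with overwhelming probability if it fails with probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if, for every $\epsilon>0$, $|X|\le N^\epsilon Y$ with overwhelming probability, uniformly in all indices. We use $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_\infty$ for the largest modulus of a coordinate. The constants $c,C$ may change from line to line.

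\section{Main Theorems}

Define polynomials $p_k$, $k\ge1$, by $p_k(2\cos\vartheta)=\frac2k\cos k\vartheta$. Their derivatives $p_k'(2\cos\vartheta)=\sin k\vartheta/\sin\vartheta$ are orthonormal with respect to $\rho$.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $H$ be a Wigner matrix. For all large $N$ there is a coupling of $H$ with a GOE matrix $G$ such that, with probability at least $1-N^{-c}$,
\begin{equation}\label{coupling}
\max_{1\le j\le N}\Big|\lambda_j(H)-\lambda_j(G)-\frac1N P_N(\gamma_j)\Big|\le N^{-1-c},
\end{equation}
where $P_N$ is the random cubic polynomial
\[
P_N=\sum_{k=1}^4\big(\Tr p_k(H)-\Tr p_k(G)\big)\,p_k'.
\]
\end{thm}

\begin{remark}
The correction cannot be omitted. The mean of $\Tr p_4(H)$ depends on the fourth cumulant of the entries, and $\Tr H^2$ is constant for a sign matrix but not for $G$. The theorem says that, at resolution $N^{-1-c}$, the first four traces carry all the dependence of the spectrum on the entry laws. We have not tried to optimize $c$.
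\end{remark}

The coefficients of $P_N$ have bounded second moments, and $\gamma_{j+1}-\gamma_j=O(N^{-2/3})$. This gives the following corollary, after decreasing $c$.

\begin{cor}
Under the coupling of Theorem \ref{main}:
\begin{enumerate}
\item[(i)] with probability at least $1-N^{-c}$, each of the $N-1$ gaps of $H$ differs from the corresponding gap of $G$ by at most $N^{-1-c}$;
\item[(ii)] $N\max_j|\lambda_j(H)-\lambda_j(G)|$ is bounded in probability.
\end{enumerate}
\end{cor}

By (i), every bounded function of the full sequence of rescaled gaps that is Lipschitz in the maximum norm, uniformly in $N$, has a universal expectation. By (ii), the maximal deviation $\max_jN\rho(\gamma_j)|\lambda_j-\gamma_j|$ is universal up to a bounded error. For matrices with a Gaussian component, statements of this last type were obtained in \cite{BLZ}.

We now turn to \eqref{pairs}. Let $R_k$ be the correlation functions of the bulk scaling limit of the GOE with unit density. Put
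\begin{align*}
\sigma_f^2={}&2\int f(x)^2R_2(0,x)\,dx+4\iint f(x)f(y)R_3(0,x,y)\,dx\,dy\\
&+\iiint f(x)f(z-y)\big[R_4(0,x,y,z)-R_2(0,x)R_2(y,z)\big]\,dx\,dy\,dz.
\end{align*}

\begin{thm}\label{clt}
Let $H$ be a Wigner matrix, let $\chi\in C_c^\infty(-2,2)$ be real, and let $f\in C_c^\infty(\R)$ be real and even. Then $N^{-1/2}(S_N(H)-\E S_N(H))$ converges, in distribution and with all moments, to a centered Gaussian variable of variance $\sigma_f^2\int\chi^2\rho$.
\end{thm}

\begin{remark}
Theorem \ref{clt} does not follow from Theorem \ref{main}, because an error $N^{-c}$ in each of $N$ terms is not small compared with $\sqrt N$. Both theorems are stated and proved for real symmetric matrices only.
\end{remark}

\section{Proof of Theorem \ref{main}}

We first fix notation and state the results that we quote. Let $E_e$ be the standard orthonormal basis of the symmetric matrices for $\langle A,B\rangle=\Tr AB$. It is indexed by the $n=N(N+1)/2$ unordered pairs $e=\{a,b\}$. Write $H=N^{-1/2}\sum_e\xi_eE_e$, so that $\E\xi_e^2=2$ for off-diagonal $e$. Let $u_j$ be orthonormal eigenvectors, $R(z)=(H-z)^{-1}$, and $\mm(z)=\int(x-z)^{-1}\rho(x)dx$.

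By \cite{EYY} and \cite{BEKYY},
\begin{gather}
\lambda_j-\gamma_j\prec N^{-2/3}\min(j,N+1-j)^{-1/3},\qquad u_j(a)\prec N^{-1/2},\qquad \sum_au_j(a)\prec1,\label{rigid}\\
R_{ab}(z)-\delta_{ab}\mm(z)\prec\big(N\dist(z,[-2,2])\big)^{-1/2}\label{local}
\end{gather}
for $|z|\le10$ at distance at least $N^{-1/2}$ from $[-2,2]$. These bounds are uniform over uniformly subgaussian laws and do not require identical distributions. By \cite[Lemma 2.4 and Theorem 2.5]{CES}, for fixed $k$, deterministic traceless $A_i$ with $\|A_i\|\le1$, and $|z_i|\le10$ with $|\im z_i|=\zeta\in[N^{-1/2},1]$,
\begin{equation}\label{ces}
\Tr R(z_1)A_1\cdots R(z_{2k})A_{2k}\prec N\zeta^{1-k}.
\end{equation}

Let $\xi'$ have the law of an off-diagonal coordinate, and put
\[
\phi_2(x)=x^2-2,\qquad \phi_3(x)=\E(\xi'-x)^3.
\]
Let $\Xi_2,\Xi_3$ be the symmetric matrices with zero diagonal and entries $\phi_2(\xi_e)$, $\phi_3(\xi_e)$. These entries are centered, so $\|\Xi_2\|,\|\Xi_3\|\prec\sqrt N$. Call $H$ \emph{good} if these two bounds, the bounds \eqref{rigid} and the bounds $\xi_e\prec1$ all hold with the factor $\psi$ in place of $N^\epsilon$. Here $\psi=N^{o(1)}$, $\psi\ge\log N$, is chosen so that $H$ is good with overwhelming probability. For good $H$ the vector $x=N\lambda(H)$ satisfies, with room to spare,
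\begin{equation}\label{count}
\text{every interval of length $\ell\ge\psi^2$ contains at most $\ell/2$ of the $x_j$.}
\end{equation}

Given such an $x$, split $\{1,\dots,N\}$ into \emph{blocks} by cutting at every gap $x_{j+1}-x_j\ge1$. Each block has size and diameter at most $2\psi^2$. Let $\mathcal Y$ be the space of symmetric block diagonal matrices. The next lemma is proved in Appendix 1.

\begin{lemma}\label{pert}
There is an analytic map $Y$ from the symmetric matrices $b$ with $\|b\|_\infty\le\psi^{-5}$ to $\mathcal Y$ such that $Y(b)$ has the same eigenvalues as $\diag(x)+b$, and
\[
\|D^kY(b)[b_1,\dots,b_k]\|\prec\|b_1\|_\infty\cdots\|b_k\|_\infty\qquad\text{for each }k\ge1.
\]
For $j,j'$ in the same block $C$,
\begin{equation}\label{second}
Y(b)_{jj'}=x_j\delta_{jj'}+b_{jj'}+\sum_{k\notin C}w_kb_{jk}b_{kj'}+O_\prec(\|b\|_\infty^3),
\end{equation}
where $2w_k=(x_j-x_k)^{-1}+(x_{j'}-x_k)^{-1}$.
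\end{lemma}

Put $H_t=e^{-t/2}H+(1-e^{-t})^{1/2}G$, with $G$ independent of $H$. The eigenvalues of $H_t$ follow Dyson Brownian motion. We measure the distance between two ensembles by
\[
d(H,H')=\inf\E\min\big(1,N\|\lambda(H)-\lambda(H')\|_\infty\big),
\]
the infimum being over all couplings. Dyson Brownian motions driven by the same noise preserve the coordinatewise order \cite[Lemma 4.3.6]{AGZ}, and a common shift of the initial data decays as $e^{-t/2}$. Hence
\begin{equation}\label{contr}
d(H_t,H'_t)\le d(H,H').
\end{equation}

Call $V$ \emph{normalized} if it is a Wigner matrix multiplied by the constant $1+O(1/N)$ that makes $\sum_b\E V_{ab}^2=1$. Here the entry laws may depend on $N$, with uniform constants. Let $\lambda(t),\lambda'(t)$ be Dyson Brownian motions driven by the same noise and started from the spectra of normalized matrices $V,V'$. The theorem of Landon and Xian \cite[Theorem 1.2]{LX} gives, for $0<t<1$,
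\begin{equation}\label{LX}
\lambda_j(t)-\lambda'_j(t)=\frac1N\sum_{k\ge1}e^{-kt/2}a_k\,p_k'(\gamma_j)+O_\prec\Big(\frac1{N^2t^3\rho(\gamma_j)}\Big),
\end{equation}
where $a_k=\sum_ip_k'(\gamma_i)(\lambda_i(0)-\lambda'_i(0))\prec k$. In \cite{LX} the main term is written as
\[
\frac{e^{-t/2}}{N\im\mm(z)}\,\im\sum_i\frac{\lambda_i(0)-\lambda'_i(0)}{\gamma_i-z},\qquad z=w+\frac1w,\quad w=e^{-t/2-\mathrm i\vartheta},\quad\gamma_j=2\cos\vartheta.
\]
The form \eqref{LX} follows from $\mm(z)=-w$ and $(z-x)^{-1}=\sum_kw^kp_k'(x)$. The matrices $V,V'$ need not be independent, since both can be compared with a third, independent one.

We say that a Wigner matrix $M$ has Gaussian component $s$ if it has the law of $A+\sqrt s\,G$, where $A$ has independent entries and is independent of $G$. Matching the row sums of the variances shows that, for small $s$,
\begin{equation}\label{alpha}
M\overset{d}{=}\alpha V_{s/2},\qquad V\text{ normalized},\quad\alpha=1+O(1/N)\text{ deterministic}.
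\end{equation}

We shall use a family $H(s)$, $0\le s\le1/L$, with $H(0)=H$ and Gaussian component $s$. Let $\mu_e$ be the law of $\xi_e$, let $v_e$ be its variance, and put $L=4/\min_e v_e$. Let $\tilde\mu_e$ be a centered two-point law with variance $v_e-2/L$ and the same third moment as $\mu_e$. The coordinates of $H(s)$ are independent, with laws
\[
\mu_{e,s}=\big((1-Ls)\mu_e+Ls\,\tilde\mu_e\big)*\mathcal N(0,2s).
\]
Every moment of $\mu_{e,s}$ is a polynomial in $s$, and the first three are constant.

Theorem \ref{main} follows from three propositions. The first is the main step.

\begin{prop}\label{p1}
Let $\sigma=N^{-1/2000}$ and $t=2\sigma^2N/n$. Then $d(H,H_t)\prec\sigma^3$.
\end{prop}

\begin{prop}\label{p2}
Fix $a>0$ and let $N^{-1+a}\le t_1\le T\le N^{-a}$. Then
\[
d\big(H_{t_1},H(T)_{t_1}\big)\prec(Nt_1)^{-1/2}+T^{1/2}.
\]
\end{prop}

\begin{prop}\label{p3}
There is an absolute $b_0>0$ such that, for $K\le N^{b_0}$ and large $N$, any two normalized matrices $V,V'$ can be coupled so that
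\[
\E\min\Big(1,\max_{5\le k\le K}|\Tr p_k(V)-\Tr p_k(V')|\Big)\le N^{-1/11}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t$ be as in Proposition \ref{p1}, so that $Nt$ is of order $\sigma^2$, and put $t_1=\lceil\sigma^{-5/2}\rceil t$. By \eqref{contr} and the triangle inequality, $d(H,H_{t_1})\prec\sigma^{1/2}$. Let $T=N^{-b}$ for a small absolute constant $b$, and let $M=H(T)_{t_1}$. Since $Nt_1$ is of order $\sigma^{-1/2}$, Proposition \ref{p2} gives
\begin{equation}\label{HM}
d(H,M)\prec\sigma^{1/4}+T^{1/2}.
\end{equation}

Both $M$ and $G$ have Gaussian component $T$. Write them as $\alpha V_{T/2}$ and $\alpha'V'_{T/2}$ by \eqref{alpha}. Couple $V$ and $V'$ by Proposition \ref{p3} with $K=\lfloor T^{-2}\rfloor$, and apply \eqref{LX}. The terms $k>K$ are negligible. For $k\le K$, Taylor's formula and \eqref{rigid} give
\begin{equation}\label{ak}
a_k=\Tr p_k(V)-\Tr p_k(V')+O_\prec(k^3/N).
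\end{equation}
So, outside an event of probability $N^{-1/25}$, the terms $5\le k\le K$ contribute $O_\prec(K^2N^{-1-1/20})$. The error in \eqref{LX} is $O_\prec(N^{-5/3}T^{-3})$. The terms $k\le4$ are $1/N$ times a cubic polynomial in $\gamma_j$. Multiplication by $\alpha$ or $\alpha'$ adds a linear polynomial, up to $O_\prec(N^{-5/3})$.

Gluing this coupling to the one in \eqref{HM}, we obtain \eqref{coupling} with some polynomial $\sum_{k\le4}q_kp_k'$, $q_k\prec1$, in place of $P_N$. To identify $q_k$, multiply by $p_k'(\gamma_j)$ and sum over $j$. Orthonormality and the argument for \eqref{ak} give $q_k=\Tr p_k(H)-\Tr p_k(G)+O(N^{-c})$. Decreasing $c$ finishes the proof.
\end{proof}

\section{Eigenvector Estimates}

The two lemmas of this section rest on estimates with failure probability $\exp(-cN^{3/2})$. This will allow a union bound over everything that the eigenvalues can reveal.

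Put $\zeta=N^{-1/12}$. For $\omega\in\zeta\Z\cap[-3,3]$, let $P_\omega$ be the spectral projection of $H$ onto $[\omega-2\zeta,\omega+2\zeta]$. Then
\begin{equation}\label{proj}
P_\omega\le5\zeta\im R(\omega+\mathrm i\zeta).
\end{equation}
Let $\omega_j$ be the grid point nearest to $\gamma_j$. Below, $|d|\le N^{1/2}$, and sums run over those $j$ for which $u_{j+d}$ is defined.

Let $\mathcal A$ be a set of good matrices of probability at least $1/2$. Apply the bounded differences inequality \cite{McD} to the Hamming distance from $\mathcal A$. Outside an event of probability $\exp(-cN^{3/2})$, the matrix $H$ differs from some $H'\in\mathcal A$ in at most $N^{7/4}$ coordinates. If $H$ is good, then $|H-H'|^2\prec N^{3/4}$ and $|\lambda_{j+d}-\omega_j|\le\zeta$. Let $P'_\omega$ be the projections of $H'$. Since $(H'-\lambda_j)u_j=(H'-H)u_j$,
\begin{equation}\label{approx}
\sum_j|(1-P'_{\omega_j})u_{j+d}|^2\le\zeta^{-2}|H-H'|^2\prec N^{11/12}.
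\end{equation}
The implied bounds here are deterministic, with a loss of a fixed power of $\psi$.

\begin{lemma}\label{rare}
For deterministic traceless matrices $A_1,\dots,A_N$ of norm at most $1$,
\[
\PP\Big(H\text{ is good},\ \sum_j|u_j^TA_ju_{j+d}|>N^{24/25}\Big)\le\exp(-cN^{3/2}).
\]
\end{lemma}

\begin{proof}
Let $S=\im R(\omega+\mathrm i\zeta)$. By \eqref{proj} and \eqref{ces},
\[
\|P_\omega A_jP_\omega\|^{2k}\le(5\zeta)^{2k}\Tr(SA_jSA_j^T)^k\prec N\zeta^{k+1}.
\]
As $k$ is arbitrary, $\|P_\omega A_jP_\omega\|\prec\zeta^{1/2}$. Let $\mathcal A$ be the set of good matrices for which all these norms are at most $N^{1/1000}\zeta^{1/2}$. By \eqref{approx} and the Cauchy--Schwarz inequality, replacing $A_j$ by $P'_{\omega_j}A_jP'_{\omega_j}$ changes the sum by at most $N^{23/24+o(1)}$. After the replacement the sum is at most $N^{23/24+1/1000}$.
\end{proof}

\begin{lemma}\label{qe}
With overwhelming probability, simultaneously for $\Xi\in\{\Xi_2,\Xi_3\}$, all $|d|\le N^{1/2}$ and all traceless diagonal matrices $D,D'$ of norm at most $1$,
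\[
\sum_j|u_j^TD\,\Xi\, D'u_{j+d}|^2\le N^{23/12+o(1)}.
\]
\end{lemma}

\begin{proof}
Fix $D,D'$ and let $S$ be as above. Then
\[
\E\Tr(D\Xi D'SD'\Xi DS)=\sum_{a_1,\dots,a_4}D_{a_1}D'_{a_2}D'_{a_3}D_{a_4}\,\E\big[\Xi_{a_1a_2}S_{a_2a_3}\Xi_{a_3a_4}S_{a_4a_1}\big].
\]
The last expectation is $O(1)$ by \eqref{local}. By exchangeability, it depends only on which indices coincide. By inclusion and exclusion, the sum is therefore a bounded combination of sums of $D_{a_1}D'_{a_2}D'_{a_3}D_{a_4}$ in which some indices are identified and the resulting indices run freely. Such a sum vanishes if some index is left alone, since $D$ and $D'$ are traceless. Otherwise it is at most $N^2$.

By \eqref{proj} and Markov's inequality, the set $\mathcal A$ of good matrices with
\[
\sum_\omega|P_\omega D\Xi D'P_\omega|^2\le C\zeta N^2
\]
has probability at least $1/2$. Take $H'\in\mathcal A$ as in \eqref{approx}, with its matrix $\Xi'$. First replace $\Xi$ by $\Xi'$, and then insert the projections $P'_{\omega_j}$. Up to a power of $\psi$, the sum in the lemma is at most
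\[
|\Xi-\Xi'|^2+\|\Xi'\|^2N^{11/12}+\zeta N^2\le N^{23/12+o(1)}.
\]
For good $H$ this fails with probability at most $\exp(-cN^{3/2})$. A union bound over an $N^{-2}$-net of pairs $(D,D')$, of size $\exp(CN\log N)$, finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{p1}}

Put
\[
m=\sigma^2N,\qquad W=\sigma^{-2},\qquad\delta=\sigma^3,\qquad\theta=\sigma^{22},\qquad h=N^{-10},\qquad\kappa=4N/n.
\]
Thus $t=2m/n$ and $m\kappa=2Nt$.

\medskip\noindent\textit{Step 1. The resampling walk.}
Run a Poisson clock of rate one on $[0,m]$. At each ring, choose $e$ uniformly and draw a fresh variable $\xi'$ with law $\mu_e$. Add $N^{-1/2}yE_e$ to the matrix, where $y=\xi'-\xi_e$ and $\xi_e$ always refers to the initial matrix. Unless some $e$ is chosen twice, which has probability $O(\sigma^4)$, this only resamples some coordinates of $H$. So it is enough to compare the resulting matrix with $H_t$.

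From now on we condition on the event that $H$ is good and satisfies the conclusion of Lemma \ref{qe}. Let $U=(u_1,\dots,u_N)$, let $x=N\lambda(H)$, and let $\hat x$ be $x$ rounded to $h\Z$. Multiply the two matrices by $N$ and conjugate by $U$. Up to errors of norm $O_\prec(N^{-1/2})$, they become $\diag(\hat x)+b$ and $\diag(\hat x)+b^G$. Here $b$ is the sum of the jumps $N^{1/2}y\,U^TE_eU$, and
\[
b^G=-\tfrac t2\diag(\hat x)+N\sqrt t\,G.
\]
Given $H$, a jump has mean $-\diag(x)/n$ and entries $O_\prec(N^{-1/2})$. For off-diagonal $e$,
\begin{equation}\label{ymom}
\E[y^2\mid H,e]=4+\phi_2(\xi_e),\qquad\E[y^3\mid H,e]=\phi_3(\xi_e).
\end{equation}
We shall use the Burkholder--Rosenthal inequality in the following form: a martingale with predictable variation $O_\prec(v)$ and jumps $O_\prec(w)$ is $O_\prec(\sqrt v+w)$. It gives $\|b\|_\infty\prec\sigma$ along the whole path. Also $\|b^G\|_\infty\prec\sigma$.

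\medskip\noindent\textit{Step 2. Reduction to a band.}
Apply Lemma \ref{pert} to $\hat x$. Call $k$ far from a block if $\hat x_k$ is at distance more than $W/2$ from it. We claim that the far part of the sum in \eqref{second} satisfies
\begin{equation}\label{far}
\sum_{k\text{ far}}w_kb_{jk}b_{kj'}=Nt\,\delta_{jj'}\sum_{k\text{ far}}w_k+O_\prec(\sigma^3).
\end{equation}
By \eqref{count}, $\sum|w_k|\prec1$ and $\sum_{k\text{ far}}w_k^2\le C/W$. The off-diagonal entries of $b$ are martingales. So the compensator of the left side of \eqref{far} is
\[
\frac{mN}{n}\sum_{k\text{ far}}w_k\sum_e\E[y^2\mid H,e]\,(U^TE_eU)_{jk}(U^TE_eU)_{kj'}.
\]
With $4$ in place of $\E[y^2\mid H,e]$, this is exactly the main term. The function $\phi_2$ in \eqref{ymom} produces bilinear forms of $\Xi_2$ in vectors of length $O_\prec(N^{-1/2})$, and contributes $O_\prec(\sigma^2N^{-1/2})$. The diagonal $e$ contribute less.

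Since the matrices $U^TE_eU$ are orthonormal, a unit linear functional of a jump has second moment $O_\prec(1/N)$. So the martingale part of \eqref{far} has predictable variation $O_\prec(\sigma^4/W+\sigma^2/N)$, and its jumps are $O_\prec(N^{-1/2})$. This proves \eqref{far}. For $b^G$ the same estimate holds, since the terms are independent in $k$.

Let $\mathcal V$ be the space of symmetric matrices supported on $\{(j,k):|\hat x_j-\hat x_k|\le W\}$, and let $\Pi$ be the orthogonal projection onto it. Pairs in this band satisfy $|j-k|\le W$. We index the orthonormal coordinates of $\mathcal V$ by $i$.

By \eqref{second} and \eqref{far}, the spectra of $\diag(\hat x)+b$ and $\diag(\hat x)+b^G$ are $\Psi(\Pi b)$ and $\Psi(\Pi b^G)$, up to $O_\prec(\sigma^3)$. The map $\Psi$ depends only on $\hat x$. On the unit ball it has Lipschitz constant $O_\prec(1)$ for the maximum norms. By Kantorovich duality, applied for each of the finitely many values of $\hat x$, it now suffices to prove
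\begin{equation}\label{goal}
\E F(\Pi b)-\E F(\Pi b^G)\prec\sigma^3,
\end{equation}
uniformly over functions $F=F_{\hat x}$ on $\mathcal V$ that are $1$-Lipschitz for $\|\cdot\|_\infty$.

Let $X_s$ be the projected walk at time $s$, so that $X_m=\Pi b$. Its jumps are
\[
\Delta=N^{-1/2}yZ_e,\qquad Z_e=\Pi(NU^TE_eU).
\]
We have $\|Z_e\|_\infty\prec1$, $|Z_e|^2\prec NW$ and $\sum_eZ_e\otimes Z_e=N^2\,\mathrm{Id}$. The last identity implies, for any vectors $v_e$,
\begin{equation}\label{bessel}
\Big|\sum_ev_e\otimes Z_e\Big|^2\le N^2\sum_e|v_e|^2.
\end{equation}

We also need, for $q=1,2$ and every coordinate $i$, the bound
\begin{equation}\label{cancel}
\Big|\sum_{e\text{ off-diagonal}}\phi_{q+1}(\xi_e)\,Z_e(i)\,Z_e^{\otimes q}\Big|^2\prec N^4(NW)^{q-1}\theta.
\end{equation}
If $i=(j,k)$ and $e=\{a,b\}$, then $Z_e(i)$ is a bounded multiple of $N(u_j(a)u_k(b)+u_k(a)u_j(b))$. So each coordinate of the tensor in \eqref{cancel} is a bounded combination of terms $Nu_l^TD\,\Xi_{q+1}D'u_{l'}$, where $(l,l')$ is its last band index.

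For $q=1$, the diagonal matrices $D,D'$ have entries $\sqrt Nu_j(a)$ and $\sqrt Nu_k(a)$. By \eqref{rigid}, they are within $O_\prec(N^{-1/2})$ of traceless matrices. Lemma \ref{qe} then gives the bound $N^4WN^{-1/12}$.

For $q=2$, their entries have the form $Nu_j(a)u_{j'}(a)$, where $j'$ comes from the first band index. They are traceless except for $O(W)$ values of that index, and for these values we use $\|\Xi_3\|\prec\sqrt N$. Lemma \ref{qe} gives the bound $N^5W^2N^{-1/12}$. Since $WN^{-1/12}\le\theta$, \eqref{cancel} follows.

\medskip\noindent\textit{Step 3. Removal of predictable jumps.}
We construct a process $\tilde X$, with $\tilde X_0=0$, by induction on time. Suppose that it is defined up to a time $s\in h\Z$. Let $\hat X$ be $\tilde X_s$ with its coordinates truncated to $[-N,N]$ and rounded to $h\Z$. Put $J=(\hat x,\hat X)$. This variable takes at most $\exp(N^{1.1})$ values.

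Let $\nu_J$ be the conditional law of $Z_e$ given $J$, where $e$ is uniform and independent of everything else. Call a pair $e$ \emph{regular} if it is off-diagonal and
\begin{equation}\label{reg}
\nu_J\{Z':|\langle Z_e,Z'\rangle|>\theta N\}\le\exp(-N^{1/10}).
\end{equation}
A jump in $(s,s+h]$ is regular if its pair is regular and $|\xi'|\le\psi$. On this interval, $\tilde X$ performs the regular jumps of $X$. In addition it has the constant drift $\E[\Delta\one_{\rm irr}\mid H,J]$, so that $X-\tilde X$ is a martingale.

We claim that, with overwhelming probability,
\begin{equation}\label{few}
\text{at every time at most $2\theta N^2$ pairs are irregular.}
\end{equation}
Fix a time and a value of $J$, so that $\nu_J$ is a deterministic measure. Let $r=\lceil\theta N/2\rceil$, and sample $Z'_1,\dots,Z'_r$ from $\nu_J$, independently of each other and of $H$. If \eqref{few} fails for $H$ and this value of $J$, there are $r$ disjoint off-diagonal pairs $e_1,\dots,e_r$ violating \eqref{reg}. With probability at least $\exp(-rN^{1/10})$ over the samples, there are then signs $\epsilon_l$ such that
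\begin{equation}\label{event}
\frac{\theta^2N^2}2\le\sum_{l}\epsilon_l\langle NU^TE_{e_l}U,Z'_l\rangle=N\sum_{|j-k|\le W}u_j^TA_{jk}u_k,
\end{equation}
where $A_{jk}=\sum_l\epsilon_l(Z_l')_{jk}E_{e_l}$. The matrices $A_{jk}$ are traceless. They have norm at most $C\psi^2$, because the pairs are disjoint.

Now $\theta^2/W=N^{-0.023}$ is much larger than $\psi^2N^{-1/25}$. So, for fixed samples, pairs and signs, Lemma \ref{rare} bounds the probability of \eqref{event} by $\exp(-cN^{3/2})$. There are at most $(2N^2)^r$ choices of pairs and signs. By Fubini's theorem, \eqref{few} fails for this time and this value of $J$ with probability at most
\[
\exp\big(rN^{1/10}+3r\log N-cN^{3/2}\big).
\]
A union bound over times and values of $J$ proves the claim.

By \eqref{few}, each coordinate of $X-\tilde X$ has predictable variation $O_\prec(\sigma^2\theta)$. Hence $\E\|X_m-\tilde X_m\|_\infty\prec\sigma^3$.

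\medskip\noindent\textit{Step 4. Gaussian approximation.}
Let $\Gamma$ be a standard Gaussian vector in $\mathcal V$. Put
\[
g_s(v)=\E_\Gamma F\Big(v-\frac{m-s}n\diag(\hat x)+\sqrt{\kappa(m-s)+\delta^2}\;\Gamma\Big).
\]
Then $g_m=F+O_\prec(\delta)$ and $\E g_0(0)=\E F(\Pi b^G)+O_\prec(\delta)$. So \eqref{goal} will follow from
\begin{equation}\label{deriv}
\frac{d}{ds}\E g_s(\tilde X_s)\prec\frac\sigma N.
\end{equation}

Write $g=g_s$, and let $J=(\hat x,\hat X)$ refer to the last grid time before $s$. By Dynkin's formula, the derivative in \eqref{deriv} equals
\begin{equation}\label{dynkin}
\E\Big[\one_{\rm reg}\big(g(\hat X+\Delta)-g(\hat X)-Dg(\hat X)[\Delta]\big)-\frac\kappa2\Tr D^2g(\hat X)\Big]+O(N^{-2}).
\end{equation}
Here $\Delta$ is a fresh jump, and the error accounts for replacing $(x,\tilde X_s)$ by $(\hat x,\hat X)$. Both $g$ and $\hat X$ are functions of $J$. We may therefore average over $\Delta$ conditionally on $J$ alone.

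Write $g(v)=\E_\Gamma\bar g(v+\delta\Gamma)$, where $\bar g$ is $1$-Lipschitz, so that $\sum_i|\partial_i\bar g|\le1$. Let $\mathrm{He}_k(\Gamma)$ be the $k$-th Hermite tensor. By the Cameron--Martin formula,
\[
\partial_ig(\hat X+u\Delta)=\E_\Gamma\Big[\partial_i\bar g(\hat X+\delta\Gamma)\sum_{k\ge0}\frac{u^k\langle\Delta^{\otimes k},\mathrm{He}_k(\Gamma)\rangle}{k!\,\delta^k}\Big].
\]
Integrate over $0\le u\le1$. The conditional expectation of the bracket in \eqref{dynkin} becomes $\E_\Gamma\sum_i\partial_i\bar g(\hat X+\delta\Gamma)\,\beta_i$, where
\[
\beta_i=\sum_{k\ge1}\frac{\langle\Theta_{i,k},\mathrm{He}_k(\Gamma)\rangle}{(k+1)!\,\delta^k}-\frac{\kappa\,\Gamma(i)}{2\delta},\qquad
\Theta_{i,k}=\E\big[\one_{\rm reg}\Delta(i)\Delta^{\otimes k}\mid J\big].
\]
This is at most $\E_\Gamma\max_i|\beta_i|\le C\max_i\|\beta_i\|_{L^p}$ in modulus, with $p=\log N$. Let $\mathsf e_i$ be the $i$-th basis vector of $\mathcal V$. By Gaussian hypercontractivity,
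\begin{equation}\label{hyper}
\|\beta_i\|_{L^p}^2\le\frac p{\delta^2}\,|\Theta_{i,1}-\kappa\mathsf e_i|^2+\sum_{k\ge2}\frac{p^k}{k!\,\delta^{2k}}\,|\Theta_{i,k}|^2.
\end{equation}

For $k=1,2$ we condition also on $H$. The constant $4$ in \eqref{ymom}, summed over all $e$, gives exactly $\kappa\mathsf e_i$. The functions $\phi_2,\phi_3$ are controlled by \eqref{cancel}. The irregular pairs satisfy the same bound, by \eqref{bessel} and \eqref{few}. The restriction $|\xi'|\le\psi$ and the failure of \eqref{few} contribute $O_\prec(N^{-D})$ for every $D$. Thus
\begin{equation}\label{low}
|\Theta_{i,1}-\kappa\mathsf e_i|^2\prec\theta N^{-2},\qquad|\Theta_{i,2}|^2\prec W\theta N^{-2}.
\end{equation}

For $k\ge3$, let $\Delta'$ come from an independent copy of $(H,e,\xi')$ given $J$. Then
\[
|\Theta_{i,k}|^2=\E\big[\one_{\rm reg}\one_{\rm reg}'\,\Delta(i)\Delta'(i)\,\langle\Delta,\Delta'\rangle^k\mid J\big].
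\]
For regular jumps we always have $\Delta(i)\Delta'(i)\prec1/N$ and $\langle\Delta,\Delta'\rangle\prec W$. By \eqref{reg}, we have $\langle\Delta,\Delta'\rangle\prec\theta$ outside an event of conditional probability $\exp(-N^{1/10})$. The contribution of that event to \eqref{hyper} is negligible, since $pW/\delta^2\prec N^{0.004}$. Off that event, $p|\langle\Delta,\Delta'\rangle|\le\delta^2$, so the series is dominated by its first term. Finally, $\sum_eZ_e\otimes Z_e=N^2\,\mathrm{Id}$ gives $\E[\langle\Delta,\Delta'\rangle^2\mid J]\prec W/N$. Therefore
\[
\sum_{k\ge3}\frac{p^k}{k!\,\delta^{2k}}\,|\Theta_{i,k}|^2\prec\frac1N\cdot\frac\theta{\delta^6}\cdot\frac WN=\frac{\sigma^2}{N^2}.
\]
By \eqref{low}, the terms $k=1,2$ are smaller. This proves \eqref{deriv}, and with it Proposition \ref{p1}.\qed

\section{Proof of Proposition \ref{p2}}

By a dyadic decomposition of $[0,T]$, it is enough to show that
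\begin{equation}\label{dyad}
d\big(H(s)_{t_1},H(s')_{t_1}\big)\prec(N\tau)^{-1/2}+\tau^{1/2},
\end{equation}
where $\tau=\max(s,t_1)$ and $s\le s'\le\min(s+\tau,T)$. Write the two matrices as $A+\sqrt{\tau/2}\,G$ and $A'+\sqrt{\tau/2}\,G$. Let $\pi_e$ be the difference between the laws of the $e$-th coordinates of $A'$ and $A$. Its moments of order at most three vanish, and each higher moment is $O(\tau)$.

Let $F:\R^N\to[0,1]$ be $1$-Lipschitz for $\|\cdot\|_\infty$, and put
\[
g(M)=\E F\big(\lambda(M+N\sqrt{\tau/2}\,G)\big).
\]
By duality we must bound $\E g(NA')-\E g(NA)$. Interpolate linearly between the two laws of each coordinate. The derivative along the interpolation is
\begin{equation}\label{lind}
\sum_e\E\int g\big(N\bar A+N^{1/2}(w-\xi_e)E_e\big)\,\pi_e(dw),
\end{equation}
where $\bar A$ is the interpolating matrix and $\xi_e$ are its coordinates. Up to the factor $\sqrt{1-\tau/2}$, it is a Wigner matrix. We may assume that it is good and that $|w|\le\psi$.

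Apply Lemma \ref{pert} to $N\lambda(\bar A)$, and let $U$ be the matrix of eigenvectors. The integrand in \eqref{lind} is $g(Y_e(w-\xi_e))$, where $Y_e(u)=Y(uN^{1/2}U^TE_eU)$. For $|u|\le2\psi$ and $k\ge1$,
\begin{equation}\label{Ye}
\|Y_e^{(k)}\|_\infty\prec N^{-k/2},\qquad|Y_e^{(k)}|\prec N^{(1-k)/2},\qquad\sum_eY_e'(0)\otimes Y_e'(0)=N\,\mathrm{Id}_{\mathcal Y}.
\end{equation}

Put $\delta=\sqrt{N\tau}$. Separating the block diagonal part of $G$, we can write $g(Y)=\E\bar g(Y+\delta\Gamma)$ on $\mathcal Y$. Here $\Gamma$ is standard Gaussian in $\mathcal Y$ and $\sum_i|\partial_i\bar g|\prec1$. By Gaussian integration by parts,
\[
|D^{j-1}\partial_ig|=\delta^{1-j}\,\E\big[\partial_i\bar g\cdot Q_i(\Gamma)\big]
\]
for some polynomials $Q_i$ of degree $j-1$ with bounded $L^2$ norm. Since $\E\max_i|Q_i|\prec1$,
\begin{equation}\label{l1}
\sum_i|D^{j-1}\partial_ig|\prec\delta^{1-j}.
\end{equation}

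The $k$-th derivative of $g\circ Y_e$ is a sum of terms $D^jg[Y_e^{(k_1)},\dots,Y_e^{(k_j)}]$ with $k_1+\dots+k_j=k$. Use the maximum norm for one argument and the Euclidean norm for the others. By \eqref{Ye} and \eqref{l1}, such a term is
\begin{equation}\label{term}
O_\prec\big(\delta^{1-j}N^{(j-1-k)/2}\big).
\end{equation}
In particular it is $O_\prec(\delta^{-k})$. Since $\delta\ge N^{a/2}$, we may expand in \eqref{lind} at $u=0$ to a large fixed order and drop the remainder. Only the orders $k\ge4$ survive the integration, each with a coefficient $O_\prec(\tau)$.

After summation over $e$, the term \eqref{term} contributes $O_\prec(\delta^{3-j}N^{(j+1-k)/2})$. For $j\le k-2$ this is $O_\prec(\tau^{1/2})$. If $j\ge k-1$, then one of the arguments measured in the Euclidean norm can be taken to be $Y_e'(0)$. By the last identity in \eqref{Ye},
\[
\frac1n\sum_e|\Theta[Y_e'(0),\cdot\,]|^2\le\frac CN|\Theta|^2
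\]
for every tensor $\Theta$. So the average over $e$ gains a factor $N^{-1/2}$, and the contribution is $O_\prec(\delta^{-1})$. This proves \eqref{dyad}.\qed

\section{Proof of Proposition \ref{p3}}

Let $V$ be normalized, with resolvent $R$. Let $\tilde E$ have entries $1$ at $(a,b)$ and $(b,a)$, and zeros elsewhere. Consider the ellipse $z=w+1/w$, $|w|=1-1/K$. On it we have $\mm(z)=-w$ and $|p_k'(z)|\le CK$ for $k\le K$. By \eqref{local}, $R_{ab}-\delta_{ab}\mm\prec KN^{-1/2}$ there. With overwhelming probability, for $|s|\le N^{-1/3}$,
\[
\Tr p_k(V+s\tilde E)-\Tr p_k(V)=-\frac1{2\pi\mathrm i}\oint p_k'(z)\log\det(1+sR\tilde E)\,dz.
\]
The determinant equals $(1+sR_{ab})^2-s^2R_{aa}R_{bb}$ if $a\ne b$, and $1+sR_{aa}$ if $a=b$. So the coefficient of $s^r$ in the logarithm is a constant multiple of $\mm^r$, up to $O_\prec(KN^{-1/2})$. For $r=3$ and $a\ne b$ it is $2\mm^2R_{ab}+O_\prec(K^2/N)$.

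Since $p_k=(w^k+w^{-k})/k$, we have $\oint p_k'\mm^r\,dz=0$ for $r<k$. Also $|\sum_{a\ne b}R_{ab}|\le2N\|R\|\le CNK^2$. Let $\partial_e$ denote the derivative in $\xi_e$. It follows that, for $5\le k\le K$,
\begin{gather*}
\partial_e^r\Tr p_k\prec K^CN^{-(r+1)/2}\quad(1\le r\le4),\qquad\partial_e^5\Tr p_k\prec K^CN^{-5/2},\\
\sum_{e\text{ off-diagonal}}\partial_e^3\Tr p_k\prec K^CN^{-1/2}.
\end{gather*}
The bounds $K^CN^{-r/2}$, $r\le5$, remain valid when $\xi_e$ is changed by $O_\prec(1)$.

Let $g$ be a bounded function of $(\Tr p_k)_{5\le k\le K}$ whose partial derivatives of order at most five are bounded by $\Lambda$. Interpolate between $V$ and $V'$ as in \eqref{lind}, and expand to fifth order. The means of the coordinates agree, and for off-diagonal $e$ the variances differ by $O(1/N)$. The difference of the third moments is the same for all off-diagonal $e$. Hence the bounds above give
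\[
\E g(V)-\E g(V')\prec\Lambda K^CN^{-1/2}.
\]
A bounded $1$-Lipschitz function is within $KN^{-1/10}$ of such a $g$ with $\Lambda=CN^{4/10}$. By duality, there is a coupling for which the expectation in the proposition is $O_\prec(K^CN^{-1/10})$. It remains to take $b_0$ small.\qed

\section{Proof of Theorem \ref{clt}}

For $H=G$ the theorem is proved in Appendix 2. Fix $l\ge1$ and put $F(H)=(S_N(H)-\E S_N(G))^l$. It suffices to show that
\begin{equation}\label{moments}
\E F(H)=\E F(G)+o(N^{l/2}).
\end{equation}

Let $t=N^{-1/10}$. We first prove \eqref{moments} for $H(jt)$ with fixed $j\ge1$. Couple its spectrum with a GOE spectrum by \eqref{alpha} and \eqref{LX}. In the bulk, $|p_k'(\gamma_{i+1})-p_k'(\gamma_i)|\le Ck/N$. So corresponding bulk gaps differ by $O_\prec(N^{-2}t^{-3})$. By \eqref{rigid}, corresponding bulk eigenvalues differ by $O_\prec(1/N)$, and only $O_\prec(N)$ terms of \eqref{pairs} are nonzero. Hence $S_N(H(jt))-S_N(G)\prec N^{3/10}$, which gives \eqref{moments} for $H(jt)$.

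The case of $H$ itself now follows from the extrapolation formula
\begin{equation}\label{extra}
\E F(H)=\sum_{j=1}^K(-1)^{j-1}\binom Kj\,\E F(H(jt))+O(N^{-1}),\qquad K=40l+20,
\end{equation}
whose coefficients sum to one.

To prove \eqref{extra}, write $S_N=\sum_{i\ne j}\Phi(N\lambda_i,N\lambda_j)$. The function $\Phi$ has bounded derivatives and is supported in a square of side $O(N)$. By Fourier inversion, $S_N$ is an integral of
\[
\Tr e^{\mathrm iuNH}\,\Tr e^{\mathrm ivNH}-\Tr e^{\mathrm i(u+v)NH}
\]
against a function of $(u,v)$ whose absolute moments are all $O(N^2)$. Suppose that $H$ is obtained from a good matrix by changing boundedly many coordinates by $O(\psi)$. In these traces we can replace $NH$ by the matrix $Y$ of Lemma \ref{pert}. For each multi-index $\alpha$ in the coordinates $\xi_e$, we obtain
\begin{equation}\label{tame}
\partial^\alpha S_N\prec N^{4-|\alpha|/2},\qquad\partial^\alpha F\prec N^{4l-|\alpha|/2}.
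\end{equation}

Regard $\E F$ as a function of separate parameters $s_e$, coordinate $e$ having law $\mu_{e,s_e}$. Let $\mathcal T_e$ be the shift of $s_e$ by $t$, and let $\mathcal T=\prod_e\mathcal T_e$. Then \eqref{extra} is a bound on $(1-\mathcal T)^K\E F$ at the origin. Order the pairs and use
\[
1-\mathcal T=\sum_e(1-\mathcal T_e)\prod_{e'<e}\mathcal T_{e'}.
\]
This expands $(1-\mathcal T)^K$ into a sum over $K$-tuples of pairs.

Consider a tuple with $r$ distinct pairs, of multiplicities $k_e$. In its term, each of these $r$ coordinates is integrated against a $k_e$-th difference of $\mu_{e,s}$. The moments of this signed measure vanish up to order three, and the others are $O(t^{k_e})$. The remaining coordinates have probability laws with the original variances, so \eqref{rigid} and hence \eqref{tame} apply. Taylor expansion to a large fixed order bounds the term by $O_\prec(N^{4l}t^KN^{-2r})$. There are $O(N^{2r})$ such tuples, and $N^{4l}t^K=N^{-2}$. This proves \eqref{extra}.\qed

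\section{Appendix 1}

We prove Lemma \ref{pert} by the classical construction of an effective Hamiltonian, see \cite{Kato}. For a block $C$, let $c_0$ be the midpoint of the $x_j$, $j\in C$. Take the circle centered at $c_0$ that encloses these points and passes at distance $1/2$ from the extreme ones. It is at distance at least $1/2$ from every $x_j$. On it, $\sum_j|z-x_j|^{-1}=O(\psi^2)$ by \eqref{count}.

Let $b$ be complex with $\|b\|_\infty\le2\psi^{-5}$. The matrix with entries $|z-x_j|^{-1/2}b_{jk}|z-x_k|^{-1/2}$ then has Euclidean norm $O(\psi^{-3})$. So the Neumann series for the resolvent converges, and the matrices
\[
M_r(b)=\frac1{2\pi\mathrm i}\oint(z-c_0)^r\big[(z-\diag(x)-b)^{-1}\big]_{C\times C}\,dz,\qquad r=0,1,
\]
are holomorphic in $b$, with $M_0=I+O(1/\psi)$ and $M_1=O(\psi^2)$. Define the block $C$ of $Y(b)$ to be
\[
c_0+M_0^{-1/2}M_1M_0^{-1/2}.
\]

For real symmetric $b$, let $P$ be the spectral projection of $\diag(x)+b$ inside the circle. It has rank $|C|$ by continuity. The columns of $P$ indexed by $C$, multiplied on the right by $M_0^{-1/2}$, form an orthonormal basis of its range. In this basis $\diag(x)+b$ acts as the block just defined. This proves the statement about eigenvalues. The bounds on derivatives are Cauchy's estimates.

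Finally we expand the resolvent. The first order terms of $M_0$ and $M_1$ are $0$ and $b_{jj'}$. The second order term of $M_r$ is the sum over $k\notin C$ of $b_{jk}b_{kj'}$ times the divided difference of $(z-c_0)^r/(z-x_k)$ at $x_j,x_{j'}$. The Leibniz rule for divided differences now gives \eqref{second}.\qed

\section{Appendix 2}

Here we prove Theorem \ref{clt} for the GOE. Let $\varphi_k$ be the orthonormal Hermite functions, and put
\[
h_k(x)=(N/2)^{1/4}\varphi_k\big(\sqrt{N/2}\,x\big),\qquad K(x,y)=\frac{h_N(x)h_{N-1}(y)-h_{N-1}(x)h_N(y)}{x-y}.
\]
By \cite[Chapter 7]{Meh}, the correlation functions are quaternion determinants of a $2\times2$ kernel with entries $S(x,y)$, $S(y,x)$, $-\partial_yS(x,y)$ and $I(x,y)$, where
\[
S(x,y)=K(x,y)+h_{N-1}(x)v(y),\qquad I(x,y)=\int_y^xS(s,y)\,ds-\tfrac12\sgn(x-y).
\]
Here $v'=\frac N2h_N$. For even $N$ we have $v(0)=0$. For odd $N$,
\[
v(0)=\Big(\frac N2\Big)^{1/4}\frac{\frac12-\alpha_N}{I_{N-1}},\qquad I_k=\int_0^\infty\varphi_k,\qquad \alpha_k=\sqrt{k/2}\,I_kI_{k-1}.
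\]
Integrating $\varphi_k'=\sqrt{k/2}\,\varphi_{k-1}-\sqrt{(k+1)/2}\,\varphi_{k+1}$ gives $\alpha_{k+1}-\alpha_k=\varphi_k(0)I_k$. Hence
\[
\alpha_N=\frac1{\sqrt2}\sum_{2j<N}\binom{2j}j\Big(-\frac14\Big)^j=\frac12+O(N^{-1/2}).
\]
Since $I_{N-1}$ is of order $N^{-1/4}$, we have $v(0)=O(1)$ in both cases.

Let $x=2\cos\vartheta$ and $y$ stay in a compact subset of $(-2,2)$, and put $\Omega(x)=\pi N\int_x^2\rho$. The Plancherel--Rotach asymptotics \cite{DKMVZ} state that $h_N(x)$ and $h_{N-1}(x)$ are, respectively,
\[
(\pi\sin\vartheta)^{-1/2}\cos\big(\Omega(x)\pm\tfrac\vartheta2-\tfrac\pi4\big)+O(1/N).
\]
Their $k$-th derivatives are $O(N^k)$. It follows that $v=O(1)$, that $\int_y^xh_{N-1}=O(1/N)$, and that
\[
K(x,y)=a(x,y)\frac{\sin(\Omega(y)-\Omega(x))}{\pi(x-y)}+b(x,y)\cos\big(\Omega(x)+\Omega(y)\big)+O\Big(\frac1{N|x-y|}\Big).
\]
The functions $a,b$ are smooth, and $a(x,x)=1$. To estimate $I$, integrate this expression by parts, using $K=O(N)$ when $|x-y|\le N^{-2}$. We find
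\begin{equation}\label{kernel}
\frac{|S(x,y)|}N+\frac{|\partial_yS(x,y)|}{N^2}+|I(x,y)|\le\frac C{1+N|x-y|}+\frac{C\log N}N.
\end{equation}
The same formulas show that, near each bulk point, the unfolded kernel converges to the kernel that defines the $R_k$.

The $l$-th cumulant of $S_N(G)$ is a finite sum of integrals indexed by connected diagrams. The vertices of a diagram are at most $2l$ integration variables. Its edges come from the $l$ factors of the test function and from the cycles of the quaternion determinant. The former edges have length $O(1/N)$. In microscopic variables, the latter are bounded by \eqref{kernel}. Integration along a spanning tree shows that the cumulant is $O(N(\log N)^{2l})$. For $l\ge3$ this is $o(N^{l/2})$.

For $l=2$, the diagrams with two, three and four vertices give the three terms of $\sigma_f^2$. In a connected diagram with four vertices, the two pairs are joined by at least two kernel edges, because kernel edges form cycles. So, after division by $N$, pairs at microscopic distance more than $\ell$ contribute $O(1/\ell+N^{-1}\log^2N)$. We may therefore pass to the limit under the integral, and
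\[
\frac1N\operatorname{Var}S_N(G)\longrightarrow\sigma_f^2\int\chi^2\rho.
\]
The method of moments completes the proof.\qed

\end{document}
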